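\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{nota}[thm]{Notation}

\newcommand{\eps}{\varepsilon}
\newcommand{\bits}{\{0,1\}}
\newcommand{\Dist}{\mathbb{D}}
\newcommand{\Enc}{\mathsf{Enc}}
\newcommand{\Dec}{\mathsf{Dec}}
\newcommand{\Match}{\mathsf{Match}}
\newcommand{\Keys}{\mathrm{Keys}}
\newcommand{\sk}{\mathit{sk}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\ekey}{\Delta^{\mathrm{key}}}
\newcommand{\ebit}{\Delta^{\mathrm{bit}}}
\newcommand{\espr}{\Delta^{\mathrm{spr}}}
\newcommand{\eqlift}[1]{\mathrel{=^{(\star)}_{#1}}}
\newcommand{\deferred}{\begin{proof}See Appendix~\ref{s:app}.\end{proof}}

\title{Unconditional and Obfuscation-Free Separations\\
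for Computational Differential Privacy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Differential privacy can be described by quantifying over tests or by exhibiting
witness distributions, and the theory of approximate liftings shows that the two
descriptions agree. When tests must be efficient, the two styles lead to two
definitions of \emph{computational} differential privacy, one based on
indistinguishability and one on simulation. Mironov, Pandey, Reingold and Vadhan
asked in 2009 whether these coincide. The separation in the literature relies on
differing-inputs obfuscation and keyless hash functions.

We separate the two definitions without any assumption. We construct a mechanism
that is private against polynomial-size tests for every constant $\eps>0$,
although tests of a fixed polynomial size tell it apart from every statistically
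private mechanism. Hence the dense model theorem does not extend from pairs of
distributions to mechanisms. This mechanism needs circuits of slightly
superpolynomial size. Under a sub-exponential form of the decisional
Diffie--Hellman assumption on elliptic curves, the same construction runs in
polynomial time and solves an efficiently checkable task that no statistically
private mechanism can solve, whatever its running time.
\end{abstract}

\section{Introduction}

Differential privacy~\citep{DMNS06} limits what an observer can learn about one
row of a database from the output of a randomized computation. If the row is
changed, the probability that any test accepts the output may grow only by a
factor $e^\eps$ and an additive term $\delta$. The definition places no bound on
the resources of the test, so we call it \emph{statistical} privacy.

Relational program logics prove this guarantee by constructing \emph{approximate
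liftings}~\citep{BKOZ13}. A lifting may be defined universally, by an inequality
for every set of samples~\citep{Sato16}, or existentially, by witness
distributions. \citet{BEHSS19} introduced $\star$-liftings and proved that the
two styles are equivalent. Whenever all tests are satisfied, witnesses exist.

Systems that use cryptography are private only against efficient
tests~\citep{BNO08,MPRV09}, and their verification combines liftings with
cryptographic reductions~\citep{BDGKZ13}. The two styles reappear in this
setting. The universal definition, IND-CDP, imposes the privacy inequality on
efficient tests. The existential definition, SIM-CDP, asks for a statistically
private mechanism that efficient tests cannot tell from the real one. Using the
dense model theorem~\citep{RTTV08}, \citet{MPRV09} showed that IND-CDP yields
witnesses for each \emph{pair} of adjacent databases. They asked whether the
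witnesses can be chosen consistently, so that they form a single mechanism (see
also \citealp[Open Problem 10.8]{Vadhan17}).

A positive answer would give privacy proofs a normal form: first replace the
program by an ideal one, then reason statistically. It would also mean that a
single curator can solve no more efficiently checkable tasks with computational
privacy than with statistical privacy \citep[Open Problem 10.6]{Vadhan17}.
\citet{GIKKM23} gave a negative answer under strong assumptions, including
differing-inputs obfuscation and keyless collision-resistant hashing. Their work
leaves open whether ordinary cryptography is enough, and whether the gap between
the definitions depends on cryptography at all.

\subsection*{Outline of the paper}

Section~\ref{s:bg} recalls the definitions and explains why the obvious uses of
encryption give no separation. Section~\ref{s:sep} contains our main result,
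Theorem~\ref{t:main}: IND-CDP does not imply SIM-CDP, \emph{unconditionally}. On
databases with $n$ rows, our mechanism has computational privacy parameter
$\eps=o(1)$, and it cannot be simulated even with $\eps=n$ and $\delta=1/(2n)$.
The idea is to encrypt under keys that are sampled from the data. Where a
plaintext must be correct, the data confine the key to a short list. Where a
plaintext must be hidden, they make the key uniform. The mechanism never has to
reveal which case it is in, and a two-level fingerprinting argument shows that no
statistically private mechanism can imitate it.

In Section~\ref{s:eff} we make the construction efficient. Given a sufficiently
secure public-key encryption scheme in which every string is a public key, such
as ElGamal encryption on an elliptic curve, Theorem~\ref{t:eff} separates
computational from statistical privacy with a polynomial-time mechanism and a
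polynomial-time utility function. Section~\ref{s:comp} compares both results with
earlier separations and barriers.

\section{Background} \label{s:bg}

We write $\Dist(Y)$ for the distributions over a finite set $Y$, $\mu[E]$ for the
probability of an event, and $[n]$ for $\{1,\dots,n\}$. A \emph{database} is a
tuple $D\in X^n$ of \emph{rows}. Two databases are \emph{adjacent} if they differ
in at most one row.

\begin{defi}[\citealp{DMNS06,DKMMN06}]
A mechanism $M:X^n\to\Dist(Y)$ is \emph{$(\eps,\delta)$-differentially private}
if $M(D)[E]\le e^\eps M(D')[E]+\delta$ for all adjacent $D,D'$ and all
$E\subseteq Y$.
\end{defi}

An $(\eps,\delta)$-approximate \emph{$\star$-lifting} of $\mu_1\in\Dist(A)$ and
$\mu_2\in\Dist(B)$ for a relation $\mathcal R\subseteq A\times B$ consists of two
witnesses. The first, $\eta_1$, is a distribution over $A\times(B\uplus\{\star\})$
with first marginal $\mu_1$. The second, $\eta_2$, is a distribution over
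$(A\uplus\{\star\})\times B$ with second marginal $\mu_2$. Both vanish on
$(A\times B)\setminus\mathcal R$, and $\eta_1[E]\le e^\eps\eta_2[E]+\delta$ for
every set $E$ of pairs.

\begin{thm}[\citealp{BEHSS19}] \label{t:strassen}
Such a lifting exists if and only if
$\mu_1[E]\le e^\eps\mu_2[\mathcal R(E)]+\delta$ for all $E\subseteq A$.
\end{thm}

We only lift equality, and write $\mu_1\eqlift{\eps,\delta}\mu_2$.

For the computational notions, every object depends on a security parameter
$\lambda$, which we usually omit. Databases and outputs are strings of length
polynomial in $\lambda$. A \emph{test} is a Boolean circuit, and $\mu[C]$ is the
probability that the test $C$ accepts a sample of $\mu$. Its \emph{advantage}
between $\mu$ and $\nu$ is $|\mu[C]-\nu[C]|$. A function is \emph{negligible} if
it is $\lambda^{-\omega(1)}$. We write $\mu\approx\nu$ if every sequence of
polynomial-size tests has negligible advantage.

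\begin{defi}[\citealp{MPRV09}]
A mechanism $M$ is \emph{$\eps$-IND-CDP} if, for every sequence of adjacent pairs
$D,D'$ and of polynomial-size tests $C$, there is a negligible $\delta$ with
\[
  M(D)[C]\le e^\eps M(D')[C]+\delta .
\]
It is \emph{$(\eps,\delta)$-SIM-CDP} if there is an $(\eps,\delta)$-differentially
private mechanism $M'$ such that $M(D)\approx M'(D)$ for every sequence of
databases $D$.
\end{defi}

Neither $M$ nor $M'$ is required to be efficient. The original definition of
SIM-CDP takes $\delta=0$; allowing $\delta>0$ makes a separation stronger. The
computational counterpart of Theorem~\ref{t:strassen} is the following.

\begin{thm}[\citealp{MPRV09}] \label{t:mprv}
Let $\eps$ be constant. A mechanism $M$ is $\eps$-IND-CDP if and only if, for
every sequence of adjacent pairs $D,D'$, there are distributions $\nu,\nu'$ and a
negligible $\delta$ with
\[
  M(D)\approx\nu\eqlift{\eps,\delta}\nu'\approx M(D') .
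\]
\end{thm}

We use only the ``if'' direction, which follows by chaining three inequalities.
Here $\nu$ may depend on both $D$ and $D'$, whereas SIM-CDP requires it to depend
on $D$ alone. To show that this is not always possible, it is natural to take a
statistic that cannot be released privately and to publish it in encrypted form.
The difficulty lies in choosing the key.

\paragraph*{A predictable key hides nothing.}
If the public key comes from a list of polynomial length determined by $D$, then
a test can contain all the matching secret keys. This forces a simulator to
encrypt the right value, but it also exposes that value to the adversary.

\paragraph*{A fresh key forces nothing.}
If the key is uniformly random, then the value is hidden, but a simulator may
encrypt zero instead. Nor does it help to choose between the two kinds of key by
a differentially private decision, since a simulator can make the same decision.

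\medskip
We therefore need keys that are sometimes predictable and sometimes fresh, such
that producing the key costs much less privacy than deciding which kind it is.

\begin{exa} \label{e:birthday}
Consider a list of $q$ values from $[q]$. It is either a random permutation, or a
list in which $r$ random values each fill $q/r$ random places. Read one random
entry. To someone who knows the list, the result is uniform in the first case and
has only $r$ possibilities in the second. Yet an algorithm needs about $\sqrt r$
reads to tell the cases apart, because it learns nothing until it sees a repeated
value. Our construction turns this gap in the number of reads into a gap in
privacy.
\end{exa}

We will use two standard tail bounds. By Hoeffding's inequality, a sum of $N$
independent variables in $[-1,1]$ with mean zero is at least $t>0$ with
probability at most $\exp(-t^2/(2N))$. By Chernoff's bound, a sum of independent
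bits whose mean is at least $L$ falls below $L/2$ with probability at most
$\exp(-L/8)$.

\section{Sampled Keys and the Separation Theorem} \label{s:sep}

A single list as in Example~\ref{e:birthday} gives only polynomially many keys,
so we concatenate samples from $K$ lists.

\begin{nota}
Let $b=\lceil\log_2\lambda\rceil$, $q=2^b$ and $\Sigma=\bits^b$. Fix any integer
function $K=K(\lambda)$ with $K\to\infty$ and $K=o(b/\log b)$, and put
\[
  n=2^{\lceil b/K\rceil},\qquad r=n^{12},\qquad m=q/n,\qquad d=q^{14},\qquad
  \ell=Kb .
\]
Then $n$ exceeds every fixed power of $b$, so $K=o(n)$, while $n=q^{o(1)}$.
Moreover $r^K\le q^{24}$ is polynomial in $\lambda$, and $2^\ell=q^K$ is
superpolynomial. All statements below are for sufficiently large $\lambda$.
\end{nota}

The set of \emph{slots} is $S=[K]\times\Sigma$. It is divided into the $K$
\emph{blocks} $\{\beta\}\times\Sigma$.

\begin{defi}
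A \emph{labeling} is a map $f:S\to\Sigma$. It is \emph{spread} if it is bijective
on each block, and \emph{clustered} if it takes at most $r$ values on each block.
A \emph{probe} $z\in\Sigma^K$ selects the slot $(\beta,z_\beta)$ in each block and
reads the \emph{key}
\[
  f\langle z\rangle=\bigl(f(1,z_1),\dots,f(K,z_K)\bigr)\in\bits^\ell .
\]
We write $\Keys(f)$ for the set of all keys that can be read from $f$.
\end{defi}

If $f$ is spread, then $z\mapsto f\langle z\rangle$ is a bijection onto
$\bits^\ell$. If $f$ is clustered, then $|\Keys(f)|\le r^K\le q^{24}$.

A \emph{column} is a pair $(f,u)$ of a labeling and a bit. We call it spread or
clustered if $f$ is. A \emph{table} is a list of $d$ columns, a row is a list of
$m$ tables, and a database has $n$ rows. Thus each row holds one column at each
\emph{position} $(i,j)\in[m]\times[d]$. Our mechanism will be private on all
databases, and accurate on those whose rows almost agree.

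\begin{defi}
A database is \emph{tight} if both of the following hold.
\begin{enumerate}
\item For each $i\in[m]$ there is one slot such that, at every position $(i,j)$,
  the labelings of all rows agree outside this slot.
\item At each position, either all rows hold the same bit, or all rows hold the
  same spread labeling.
\end{enumerate}
A position is a \emph{target} if all rows hold the same clustered column $(f,u)$
there. A matrix $a\in\bits^{m\times d}$ is \emph{correct} for the database if
$a_{ij}=u$ at every target $(i,j)$.
\end{defi}

The mechanism is parameterized by maps $\Enc_{ij}(k,v)$, possibly randomized, that
encrypt a bit $v$ under a key $k\in\bits^\ell$. It follows the
propose-test-release pattern of \citet{DL09}.

\begin{defi}[Sampled-key mechanism] \label{d:mech}
On input $D$, the mechanism $M$ proceeds as follows.
\begin{enumerate}
\item Draw independent uniform probes $z^1,\dots,z^m$. A row holding $(f,u)$ at
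  position $(i,j)$ \emph{proposes} the key $f\langle z^i\rangle$ and the bit $u$.
  Let $k_{ij}$ be the most frequently proposed key and $v_{ij}$ the most
  frequently proposed bit, with ties broken lexicographically.
\item Let $\ekey_{ij}$ count the rows that do not propose $k_{ij}$, and let
  $\ebit_{ij}$ count those that do not propose $v_{ij}$. Let $\espr_{ij}$ be $n$
  minus the largest number of rows that share a spread labeling at $(i,j)$. Put
  \[
    \Delta=\max_{i,j}\ \max\bigl\{\ekey_{ij},\
      \min\{\ebit_{ij},\espr_{ij}\}\bigr\}.
  \]
\item Draw $\tau\in\{1,\dots,n/4-1\}$ with probability proportional to
  $(1+1/b)^{-|\tau-n/8|}$. If $\Delta\ge\tau$, output $\bot$.
\item Otherwise, output the pairs $(k_{ij},c_{ij})$, where
  $c_{ij}=\Enc_{ij}(k_{ij},v_{ij})$ is computed with independent coins at each
  position.
\end{enumerate}
\end{defi}

All $d$ columns of a table share one probe. This is essential: the keys of an
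entire table depend on only $K$ of its slots.

\subsection{Basic Properties}

We first check that the mechanism encrypts the right bits under predictable keys.

\begin{lem} \label{l:acc}
If $D$ is tight, then with probability at least $1-1/n$ the output of $M(D)$ is
not $\bot$, and every target $(i,j)$ with column $(f,u)$ has $k_{ij}\in\Keys(f)$
and $v_{ij}=u$.
\end{lem}
\deferred

For any matrix $v\in\bits^{m\times d}$, let $M[D,v]$ be the distribution obtained
by running the first three steps on $D$ and then encrypting the entries of $v$ in
the last step. The matrix $v(D)$ of most frequent bits does not depend on the
probes, and $M(D)=M[D,v(D)]$. For fixed plaintexts the mechanism is statistically
private.

\begin{lem} \label{l:lift}
Let $\delta_0=(1+1/b)^{1-n/8}$. This quantity is negligible, and for all adjacent
$D,D'$ and all $v$,
\[
  M[D,v]\eqlift{1/b,\,\delta_0}M[D',v].
\]
\end{lem}
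\deferred

To change the plaintexts we need a property of the encryption maps.

\begin{defi} \label{d:hide}
The maps $\Enc_{ij}$ \emph{hide spread positions} if, for every polynomial size
bound, there is a negligible $\eta$ with the following property. Whenever more
than $n/2$ rows of $D$ share a spread labeling at $(i,j)$, and $v,v'$ differ only
at $(i,j)$, every test within the size bound has advantage at most $\eta$ between
$M[D,v]$ and $M[D,v']$.
\end{defi}

\begin{lem} \label{l:priv}
If the maps $\Enc_{ij}$ hide spread positions, then $M$ is $(1/b)$-IND-CDP. In
particular, it is $\eps$-IND-CDP for every constant $\eps>0$.
\end{lem}

\begin{proof}
Let $D,D'$ be adjacent, and put $v=v(D)$ and $v'=v(D')$. We claim that
\begin{equation} \label{eq:chain}
  M(D)=M[D,v]\ \approx\ M[D,v']\ \eqlift{1/b,\,\delta_0}\ M[D',v']=M(D').
\end{equation}
The lifting is Lemma~\ref{l:lift}. For the first step, let $J$ be the set of
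positions where $v$ and $v'$ differ. All counts below refer to $D$.

Every $(i,j)\in J$ has $\ebit_{ij}\ge n/4$. Otherwise more than $3n/4$ rows of $D$
would hold $v_{ij}$, and this bit would still have a strict majority in $D'$. If
some $(i,j)\in J$ also has $\espr_{ij}\ge n/4$, then $\Delta\ge n/4$ for every
choice of probes, so $M[D,v]$ and $M[D,v']$ both equal $\bot$ with certainty. In
the remaining case, more than $3n/4$ rows share a spread labeling at each position
of $J$. Changing the entries in $J$ one at a time bounds the advantage by
$md\,\eta$, which is negligible. This proves~\eqref{eq:chain}, and hence
$M(D)[C]\le e^{1/b}M(D')[C]+\delta_0+md\,\eta$ for every test $C$ within the size
bound.
\end{proof}

The witness $M[D,v']$ in~\eqref{eq:chain} depends on both databases. We will show
that this dependence cannot be removed. First we observe that suitable encryption
maps exist without any assumption, because a small circuit cannot know a random
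function at a noticeable fraction of $2^\ell$ points.

\begin{lem} \label{l:pads}
There are functions $F_{ij}:\bits^\ell\to\bits$ such that the maps
$\Enc_{ij}(k,v)=v\oplus F_{ij}(k)$ hide spread positions.
\end{lem}
\deferred

\subsection{Tracing the Slots of a Table}

We now work towards showing that the plaintexts cannot be released with
statistical privacy. This subsection treats a single table. We show that an answer
which is right on the clustered columns must visibly depend either on many slots,
or on the bits of the spread columns.

A \emph{pattern} is a partition of $S$ that refines the partition into blocks. A
\emph{random labeling with pattern $P$} gives the classes of each block distinct,
uniformly random values from $\Sigma$, independently across blocks. It is spread
exactly when $P$ is the partition $P_{\mathrm{spr}}$ into singletons. We call $P$
clustered if it has at most $r$ classes in each block. Two patterns \emph{agree
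off} a slot $s$ if they induce the same partition of $S\setminus\{s\}$. In that
case their random labelings have the same distribution on $S\setminus\{s\}$, since
a restriction of a uniform injection is a uniform injection.

\begin{lem} \label{l:paths}
There is a family $\mathcal P$ of at most $q^3/2$ patterns with the following
property. For every set $I$ of at most $n^6$ slots, there is a sequence in
$\mathcal P$ from a clustered pattern to $P_{\mathrm{spr}}$ in which any two
consecutive patterns agree off some slot outside $I$.
\end{lem}

\begin{proof}
Identify $\Sigma$ with the field $\mathbb F_q$, so that addition is bitwise. Fix
$\alpha\ne0$. For a block $\beta$ and a string $w$ with $\log_2 r\le|w|\le b$, put
\[
  C(\beta,w)=\{(\beta,\sigma)\mid w\text{ is a prefix of }\alpha\sigma\}.
\]
The sets with $|w|=\log_2 r$ form a clustered pattern $P_\alpha$. Starting from
$P_\alpha$, go through the pairs $(\beta,w)$ with $|w|<b$ in a fixed order of
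non-decreasing $|w|$, and split the class $C(\beta,w)$ into its halves
$C(\beta,w0)$ and $C(\beta,w1)$. This process ends at $P_{\mathrm{spr}}$.

Each split can be carried out along two \emph{routes}: choose one half, and move
its slots to a new class one at a time, in lexicographic order. The patterns
before and after a move agree off the slot that is moved. The two routes begin at
the same pattern and end at the same pattern, so the choice of a route has no
effect on later splits. Let $\mathcal P$ contain all patterns on both routes of
all splits, for all $\alpha\neq0$. For fixed $\alpha$ and $|w|$, the routes contain
$Kq$ moves in total. Hence $|\mathcal P|\le q(1+bKq)\le q^3/2$.

Now let $|I|\le n^6$. Distinct slots $(\beta,\sigma)$ and $(\beta,\sigma')$ share a
class of $P_\alpha$ exactly when $\alpha(\sigma-\sigma')$ begins with $\log_2 r$
zeros. This happens for fewer than $q/r$ non-zero $\alpha$. There are fewer than
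$r/2$ pairs in $I$, so some $\alpha\ne0$ puts the slots of $I$ into distinct
classes of $P_\alpha$. For this $\alpha$, every class that is split contains at
most one slot of $I$. One of its halves is therefore disjoint from $I$, and we
take the route that moves this half.
\end{proof}

A \emph{type} is an element of $\Theta=\mathcal P\times\bits$, so
$|\Theta|\le q^3$. A \emph{random table} $x$ has $d$ independent columns. Each is
generated by drawing a uniform type $(P,u)$ and then a random labeling $f$ with
pattern $P$; the column is $(f,u)$. A column determines its type. We call $x$
\emph{balanced} if every type occurs at least $d/(2q^3)$ times. By Chernoff's
bound,
\begin{equation} \label{eq:balanced}
  \Pr[x\text{ is not balanced}]\le q^3\exp(-q^{11}/8).
\end{equation}

The \emph{suspects} are the slots together with one extra symbol $\diamond$, which
stands for the bits of the spread columns. For a suspect $s$ we define the
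\emph{erased table} $x^{-s}$ and a relation between types.
\begin{itemize}
\item If $s$ is a slot, then $x^{-s}$ is obtained by setting $f(s)=0^b$ in every
  column. Types $(P,u)$ and $(P',u)$ are \emph{$s$-linked} if $P$ and $P'$ agree
  off $s$.
\item If $s=\diamond$, then $x^{-s}$ is obtained by setting $u=0$ in every spread
  column. The types $(P_{\mathrm{spr}},0)$ and $(P_{\mathrm{spr}},1)$ are
  \emph{$\diamond$-linked}.
\end{itemize}
In both cases, two $s$-linked types give the same distribution to the erased
column.

\begin{defi}
For $a\in\bits^d$ and a type $\theta$, let $W_\theta$ be the sum of $a_j$ over the
columns $j$ of $x$ that have type $\theta$. The pair $(x,a)$ \emph{accuses} a
suspect $s$ if $|W_\theta-W_{\theta'}|\ge d/(2q^6)$ for some $s$-linked types
$\theta,\theta'$.
\end{defi}

\begin{lem} \label{l:complete}
Let $x$ be balanced, and suppose that $a_j$ equals the bit of column $j$ whenever
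this column is clustered. Then $(x,a)$ accuses $\diamond$ or accuses more than
$n^6$ slots.
\end{lem}

\begin{proof}
Suppose not, and apply Lemma~\ref{l:paths} to the set $I$ of accused slots. We
obtain a clustered pattern $P$ and a sequence from $P$ to $P_{\mathrm{spr}}$.
Follow it with bit $0$, cross the $\diamond$-link, and follow it backwards with
bit $1$. After removing cycles, this joins $(P,0)$ to $(P,1)$ by fewer than $q^3$
links, each belonging to a suspect that is not accused. Thus
$|W_{(P,1)}-W_{(P,0)}|<d/(2q^3)$. But the hypotheses give $W_{(P,0)}=0$ and
$W_{(P,1)}\ge d/(2q^3)$.
\end{proof}

\begin{lem} \label{l:sound}
Fix a suspect $s$. Let $x$ be a random table, and let $a\in\bits^d$ be
conditionally independent of $x$ given $x^{-s}$. Then $(x,a)$ accuses $s$ with
probability at most $2q^6\exp(-q^2/8)$.
\end{lem}

\begin{proof}
Fix distinct $s$-linked types $\theta,\theta'$. Let $Z_j$ be $1$ if column $j$ has
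type $\theta$, $-1$ if it has type $\theta'$, and $0$ otherwise. Condition on
$x^{-s}$ and $a$. Erasure acts on each column separately, so the $Z_j$ remain
independent. They have mean zero, because $\theta$ and $\theta'$ have the same
prior probability and give the same distribution to the erased column. Since
$W_\theta-W_{\theta'}=\sum_j a_jZ_j$, Hoeffding's inequality bounds the
probability of a gap of at least $d/(2q^6)$ by
$2\exp(-d/(8q^{12}))=2\exp(-q^2/8)$. There are at most $q^6$ pairs of types.
\end{proof}

\subsection{Tracing the Rows of a Database}

By Lemma~\ref{l:complete}, a correct answer that does not accuse $\diamond$ accuses
more than $n^6$ slots of a table, whereas our mechanism probes only $K$. We now
let the rows disagree about one random suspect in each of the $m$ tables. The value
of $m$ is chosen so that the probes usually miss every disputed slot, while a
correct answer runs into many disputes. The disagreements are arranged in the
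staircase of the fingerprinting code of \citet{BS98}.

\begin{thm} \label{t:lower}
Let $A$ be an $(\eps,\delta)$-differentially private mechanism with outputs in
$\bits^{m\times d}$, where $\eps\le n$. Then there is a tight database $D$ such
that $A(D)$ is correct for $D$ with probability at most $n\delta+e^{-n}$.
\end{thm}

\begin{proof}
For each $i\in[m]$, independently draw
\begin{itemize}
\item a random table $x_i$;
\item a suspect $s_i$, equal to $\diamond$ with probability $1/2$ and to a uniform
  slot otherwise; and
\item a uniform height $t_i\in\{0,\dots,n\}$.
\end{itemize}
Define $D$ by letting the $i$-th table of row $p\in[n]$ be $x_i^{-s_i}$ if
$p\le t_i$, and $x_i$ otherwise. If $s_i$ is a slot, then the $i$-th tables of the
rows differ only at this slot. If $s_i=\diamond$, they differ only in the bits of
spread columns. So $D$ is always tight, and it is enough to bound the probability
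of a correct answer for this random $D$.

Write the output as $a=(a_1,\dots,a_m)$ with $a_i\in\bits^d$. Call $i$
\emph{marked} if $(x_i,a_i)$ accuses $s_i$, and let $N_t$ be the number of marked
indices of height $t$. Put $B=n^4/(16K)$.

\medskip\noindent\emph{No index of height $n$ is marked.}
Condition on $t_i=n$ and on $s_i$. Then $D$ is a function of $x_i^{-s_i}$ and of
variables independent of $x_i$, so Lemma~\ref{l:sound} applies to $a_i$. Summing
over $i$ gives
\begin{equation} \label{eq:top}
  \Pr[N_n>0]\le 2mq^6\exp(-q^2/8).
\end{equation}

\noindent\emph{If the answer is correct, many indices of height $0$ are marked.}
Let $G$ be the event that all $x_i$ are balanced and that at least $m/(4n)$
indices have height $0$. The expected number of such indices is at least $m/(2n)$.
By~\eqref{eq:balanced} and Chernoff's bound,
\begin{equation} \label{eq:good}
  \Pr[\neg G]\le mq^3\exp(-q^{11}/8)+\exp(-q/(16n^2)).
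\end{equation}
Condition on all tables, all heights, the suspects of the indices of positive
height, and the output $a$. This determines $D$, whether $G$ holds, and whether $a$
is correct. The suspects of the indices of height $0$ do not affect $D$, so they
remain independent with their original distribution.

Suppose that $G$ holds and $a$ is correct. If $t_i=0$, then all rows hold $x_i$,
so every clustered column of $x_i$ is at a target. By Lemma~\ref{l:complete}, such
an index is marked with probability at least $\min\{1/2,\ n^6/(2Kq)\}=n^6/(2Kq)$.
Hence $N_0$ is a sum of independent bits with mean at least
\[
  \frac{m}{4n}\cdot\frac{n^6}{2Kq}=\frac{n^4}{8K}=2B ,
\]
and therefore
\begin{equation} \label{eq:bottom}
  \Pr[G,\ a\text{ is correct},\ N_0<B]\le\exp(-B/4).
\end{equation}

\noindent\emph{The counts cannot drop sharply.}
For $p\in[n]$, let $E_p$ be the event
\[
  \sqrt{N_{p-1}}-\sqrt{N_p}\ \ge\ \sqrt B/n .
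\]
If $N_0\ge B$ and $N_n=0$, then some $E_p$ occurs. On $E_p$, the number
$N=N_{p-1}+N_p$ is positive, and
\[
  N_{p-1}-N_p\ \ge\ \frac{\sqrt B}{n}\Bigl(\sqrt{N_{p-1}}+\sqrt{N_p}\Bigr)
  \ \ge\ \frac{\sqrt{BN}}{n}.
\]

Consider a second experiment, in which $a$ is drawn from $A(D_{-p})$, where
$D_{-p}$ is $D$ with row $p$ replaced by a fixed row. Marks and counts are defined
as before. Heights $p-1$ and $p$ give the same tables in every row other than $p$.
Condition on the output and on all the random choices, except for the choice between
$p-1$ and $p$ at the indices having one of these two heights. The remaining choices
do not affect $D_{-p}$, so they are independent and uniform. The marks and $N$ are
now fixed, and $N_{p-1}-N_p$ is a sum of $N$ independent uniform signs. By
Hoeffding's inequality, $E_p$ has probability at most
$\exp(-B/(2n^2))=\exp(-n^2/(32K))$ in the second experiment.

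For fixed tables, suspects and heights, $E_p$ is a set of outputs, and the
databases $D$ and $D_{-p}$ are adjacent. Applying differential privacy and then
averaging gives, in the original experiment,
\begin{equation} \label{eq:step}
  \Pr[E_p]\le\exp\bigl(n-n^2/(32K)\bigr)+\delta .
\end{equation}

Finally, add the bounds \eqref{eq:top}, \eqref{eq:good} and \eqref{eq:bottom} to
the $n$ bounds \eqref{eq:step}. Since $K=o(n)$ and $n=q^{o(1)}$, the probability
that $a$ is correct is at most $n\delta+o(e^{-n})$. The error term does not depend
on $A$.
\end{proof}

\subsection{The Separation}

We can now state and prove the main result.

\begin{thm} \label{t:main}
There are a mechanism $M$ on databases with $n$ rows, and for each database $D$ a
test $V_D$ whose size is bounded by a fixed polynomial in $\lambda$, such that:
\begin{enumerate}
\item $M$ is $\eps$-IND-CDP for every constant $\eps>0$;
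\item $M(D)[V_D]\ge 1-1/n$ for every $D$; and
\item for every $(\eps,\delta)$-differentially private mechanism $M'$ with
  $\eps\le n$, there is a database $D$ with $M'(D)[V_D]\le n\delta+e^{-n}$.
\end{enumerate}
In particular, $M$ is not $(\eps,\delta)$-SIM-CDP for any $\eps\le n$ and
$\delta\le1/(2n)$.
\end{thm}

\begin{proof}
Let $M$ be the sampled-key mechanism with the encryption maps of
Lemma~\ref{l:pads}. The first item is Lemma~\ref{l:priv}.

If $D$ is not tight, let $V_D$ accept everything. If $D$ is tight, let $V_D$ accept
exactly the lists of pairs $(k_{ij},c_{ij})$ such that, at every target $(i,j)$
with column $(f,u)$,
\[
  k_{ij}\in\Keys(f)\qquad\text{and}\qquad c_{ij}\oplus F_{ij}(k_{ij})=u .
\]
This test stores at most $q^{24}$ keys and values of $F_{ij}$ for each of at most
$md$ targets, so its size is bounded by a fixed polynomial. The second item is
Lemma~\ref{l:acc}.

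For the third item, map each list of pairs to the matrix with entries
$c_{ij}\oplus F_{ij}(k_{ij})$, and map every other output to the zero matrix. This
map does not depend on the database, so composing it with $M'$ gives an
$(\eps,\delta)$-differentially private mechanism $A$. If $D$ is tight and $V_D$
accepts an output, then the resulting matrix is correct for $D$. Now apply
Theorem~\ref{t:lower}.

When $\delta\le1/(2n)$, the last two items give, for every large $\lambda$, a
database $D$ such that $V_D$ has advantage at least $1/2-o(1)$ between $M(D)$ and
$M'(D)$.
\end{proof}

The term $n\delta$ cannot be improved. Consider the mechanism that, with
probability $n\delta\le1$, picks a uniform row and encrypts its bits under keys
read from its labelings, and that outputs $\bot$ otherwise. It is
$(0,\delta)$-differentially private, and it passes every $V_D$ with probability at
least $n\delta$.

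\section{Efficient Mechanisms from Public-Key Encryption} \label{s:eff}

The mechanism of Theorem~\ref{t:main} is efficient except for its access to the
functions $F_{ij}$.\footnote{With fair coins, we sample $\tau$ from a distribution
on the same range within statistical distance $2^{-\lambda}$ of the stated one.
This adds $O(2^{-\lambda})$ to $\delta_0$ and changes nothing else.}
It therefore has circuits of size $\lambda^{O(K)}$, where $K$ may tend to infinity
as slowly as we like. Polynomial size cannot be reached without proving a circuit
lower bound. Indeed, if $\#\mathsf P$ has polynomial-size circuits, then for every
polynomial-size mechanism the optimal test
$\{y\mid M(D)(y)>e^\eps M(D')(y)\}$ has polynomial size. In that case IND-CDP
implies statistical privacy with negligible $\delta$.

To obtain polynomial time, we replace the functions $F_{ij}$ by public-key
encryption. We use a strong form of the dense cryptosystems of \citet{DP92}.

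\begin{defi}
A \emph{dense encryption scheme} consists of polynomial-time algorithms $\Enc$,
$\Dec$ and $\Match$, of which only $\Enc$ is randomized, such that:
\begin{enumerate}
\item every string $k\in\bits^\ell$ has a secret key $\sk$ of length $\poly(\ell)$
  with $\Match(k,\sk)=1$; and
\item if $\Match(k,\sk)=1$, then $\Dec(\sk,\Enc(k,v))=v$ always holds for
  $v\in\bits$.
\end{enumerate}
The scheme is \emph{$\gamma$-secure} if, for all large $\ell$ and uniform $k$,
tests of size $2^{\ell^\gamma}$ have advantage at most $2^{-\ell^\gamma}$ between
$(k,\Enc(k,0))$ and $(k,\Enc(k,1))$.
\end{defi}

The scheme of \citet{ElGamal85} has this form once strings are mapped to points of
an elliptic curve.

\begin{lem} \label{l:elgamal}
Suppose that for every large $\ell$ one can compute, in time $\poly(\ell)$, a prime
$p\equiv2\pmod3$ with $2^\ell<p<2^{\ell+1}$, an elliptic curve over $\mathbb F_p$
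whose group of points has prime order, and a generator $G$. Suppose also that tests
of size $2^{\ell^{\gamma'}}$ have advantage at most $2^{-\ell^{\gamma'}}$ between
$(xG,yG,xyG)$ and $(xG,yG,zG)$, for uniform $x,y,z$. Then there is a dense
encryption scheme that is $\gamma$-secure for every $\gamma\in(0,\gamma')$.
\end{lem}
\deferred

We need this decisional Diffie--Hellman assumption for some $\gamma'>1/2$. For
comparison, generic attacks require resources $2^{\Omega(\ell)}$, even when they
are given precomputed advice~\citep{CK18}.

\begin{thm} \label{t:eff}
Assume that there is a $\gamma$-secure dense encryption scheme for some
$\gamma>1/2$. Then, for a suitable choice of $K$, there are a polynomial-time
mechanism $M$ on databases with $n$ rows and a polynomial-time utility function
$U(D,y)\in\bits$ such that:
\begin{enumerate}
\item $M$ is $\eps$-IND-CDP for every constant $\eps>0$;
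\item $\Pr[U(D,M(D))=1]\ge1-1/n$ for every $D$; and
\item for every $(\eps,\delta)$-differentially private mechanism $M'$ with
  $\eps\le n$, efficient or not, there is a database $D$ with
  $\Pr[U(D,M'(D))=1]\le n\delta+e^{-n}$.
\end{enumerate}
\end{thm}

\begin{proof}
Choose a rational $\kappa\in(0,1)$ with $\gamma(1+\kappa)>1$, and let
$K=\lceil b^\kappa\rceil$. Then $\ell^\gamma\ge b^{\gamma(1+\kappa)}$, so
$2^{\ell^\gamma}$ is superpolynomial in $\lambda$.

Extend each row by a \emph{key ring}, which is a list of at most $mdq^{24}$ pairs
$(k,\sk)$. Rows still have polynomial length. Let $M$ ignore the rings and run the
sampled-key mechanism with $\Enc_{ij}=\Enc$. It runs in polynomial time.

Call $D$ \emph{complete} if it is tight and, for every target with labeling $f$ and
every $k\in\Keys(f)$, the ring of the first row contains a pair $(k,\sk)$ with
$\Match(k,\sk)=1$. If $D$ is not complete, put $U(D,y)=1$. If $D$ is complete, put
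$U(D,y)=1$ exactly when $y$ is a list of pairs $(k_{ij},c_{ij})$ such that, at every
target $(i,j)$ with column $(f,u)$,
\[
  k_{ij}\in\Keys(f)\qquad\text{and}\qquad\Dec(\sk,c_{ij})=u .
\]
Here $\sk$ is the first matching secret key listed for $k_{ij}$ in the ring of the
first row. All of these conditions can be checked in polynomial time. The second
item follows from Lemma~\ref{l:acc} and the correctness of decryption.

For the first item, it suffices by Lemma~\ref{l:priv} to show that $\Enc$ hides
spread positions. Let $D$, $(i,j)$, $v$ and $v'$ be as in Definition~\ref{d:hide},
and let $f$ be the shared spread labeling. A strict majority of the rows propose
$f\langle z^i\rangle$, so this is the key $k_{ij}$. Given a challenge $(k,c)$ with
$k$ uniform, let $z^i$ be the unique probe with $f\langle z^i\rangle=k$. It is
uniform, and it is easy to compute from $f$. Run the rest of the mechanism with
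plaintexts $v$, but use $c$ as the ciphertext at $(i,j)$. If $c$ encrypts $v_{ij}$,
the result is distributed as $M[D,v]$. If $c$ encrypts $v'_{ij}$, it is distributed
as $M[D,v']$. This reduction has size $\poly(\lambda)$, and its coins can be fixed
without lowering its advantage. So every polynomial-size test has advantage at most
$2^{-\ell^\gamma}$, which is negligible.

For the third item, let $\sk^*(k)$ be the lexicographically first secret key that
matches $k$. Given a row without a ring, attach the ring that lists $(k,\sk^*(k))$
for all $k\in\Keys(f)$ and all clustered labelings $f$ in that row. This operation
acts on each row separately, so it preserves adjacency. It also turns tight
databases into complete ones. Let $A$ attach these rings, run $M'$, and return the
matrix with entries $\Dec(\sk^*(k_{ij}),c_{ij})$, using $0$ for any entry that is
undefined. Then $A$ is $(\eps,\delta)$-differentially private, and on a tight
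database its output is correct whenever $U$ accepts. Theorem~\ref{t:lower} finishes
the proof.
\end{proof}

Taking $V_D=U(D,\cdot)$ shows that this efficient mechanism is not SIM-CDP either.

\section{Comparison with Prior Separations} \label{s:comp}

\citet{BCV16} separated computational privacy from \emph{efficient} statistical
privacy, assuming sub-exponentially secure one-way functions and two-message
witness-indistinguishable proofs. Their task has an inefficient statistically
private solution, so it does not separate IND-CDP from SIM-CDP. As in their work,
our lower bound extracts information from a cryptographic output by a computation
that the adversary cannot afford.

The closest result is that of \citet{GIKKM23}. They gave the first efficiently
checkable task that can be solved with IND-CDP but not with statistical privacy,
ruling out constant $\eps$ with $\delta=n^{-27}$. They assume differing-inputs
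obfuscation for public-coin samplers, keyless collision-resistant hash functions
with short outputs, and non-interactive witness-indistinguishable proofs.
Theorem~\ref{t:main} removes all assumptions from the resulting separation of the
definitions. Theorem~\ref{t:eff} retains an efficient mechanism and utility
function, and replaces the three assumptions by public-key encryption. We share
their idea of exploiting the bounded advice of the adversary, which in their case
limits the number of special databases that it can know. In one respect their task
is simpler than ours, since their databases are plain bit strings and our rows are
long.

\citet{GKY11} proved two barriers to separations. The first, strengthened by
\citet{BCV16}, concerns low-dimensional outputs and does not apply to ours. The
second concerns black-box constructions from primitives such as trapdoor
permutations, for a task that is fixed independently of the primitive. Our
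mechanism uses encryption only as a black box. It escapes this barrier because the
task itself refers to the scheme: the database contains secret keys, and the utility
function decrypts.

Several other ingredients come from earlier work. Fingerprinting codes were
introduced by \citet{BS98} and used for privacy lower bounds by \citet{BUV14}. Both
levels of our tracing argument use the comparison of neighboring column types from
the Boneh--Shaw code. The two routes in Lemma~\ref{l:paths} are what force many
accusations in place of one. Lemma~\ref{l:pads} is a counting argument in the style
of \citet{GK92}. The use of fresh randomness to defeat precomputed advice is
familiar from salting~\citep{CDGS18}.

\section{Conclusion}

For computational privacy, witnesses exist for every pair of adjacent databases,
but they need not come from a single mechanism. We have shown this without
assumptions, and for an efficient program that uses only public-key encryption. This
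has a consequence for verification. The program has a short privacy
proof~\eqref{eq:chain}, made of one cryptographic step and one $\star$-lifting. It
has no proof that first replaces it by an indistinguishable ideal program and then
shows that program statistically private. A logic that aims to be complete for
IND-CDP must let its cryptographic steps depend on both inputs.

Our results have limits that suggest two directions for further work. First, the
keys have only $\ell=o(\log^2\lambda)$ bits. For this reason our privacy guarantees
reach only quasi-polynomial adversaries, and Theorem~\ref{t:eff} needs
$\gamma>1/2$. We do not know whether polynomially secure encryption, or one-way
functions alone, suffice for an efficient separation. Second, our task was designed
for the purpose, and it remains open whether a natural task with an efficient
utility function shows the same gap.

\appendix
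\section{Detailed Proofs} \label{s:app}

\begin{proof}[Proof of Lemma~\ref{l:acc}]
The second condition of tightness gives $\min\{\ebit_{ij},\espr_{ij}\}=0$ at every
position. For each $i$, the probe $z^i$ selects the exceptional slot of the first
condition with probability $1/q$. So with probability at least $1-m/q=1-1/n$, no
probe selects its exceptional slot. In that case all rows propose the same key at
every position, hence $\Delta=0<\tau$ and the output is not $\bot$. At a target
$(i,j)$ with column $(f,u)$, every row proposes $f\langle z^i\rangle\in\Keys(f)$ and
$u$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:lift}]
Since $(1+1/b)^b\ge2$, we have $\delta_0\le2^{-(n/8-1)/b}$. This is negligible
because $n/b^2\to\infty$.

Fix the probes, and let $\Delta$ and $\Delta'$ be the values computed from $D$ and
$D'$. Each of $\ekey_{ij}$, $\ebit_{ij}$ and $\espr_{ij}$ is $n$ minus a maximum of
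row counts, so it changes by at most $1$ when one row is replaced. Hence
$|\Delta-\Delta'|\le1$.

If both values are at least $n/4$, then both outputs are $\bot$. Otherwise, at each
position some key is proposed by more than $3n/4$ rows of one database, and thus by
more than $n/2$ rows of each. So the keys $k_{ij}$ are the same for $D$ and $D'$. The
two outputs are then obtained by applying the same randomized map to $\tau-\Delta$
and to $\tau-\Delta'$: return $\bot$ if the argument is at most $0$, and otherwise
return the keys with encryptions of $v$.

Consecutive values of $\tau$ have probabilities within a factor $1+1/b\le e^{1/b}$ of
each other, and each endpoint of the range has probability at most $\delta_0$. A
shift by at most $1$ moves at most one endpoint out of the range. So for every set
$E$ of integers,
\[
  \Pr[\tau-\Delta\in E]\le e^{1/b}\Pr[\tau-\Delta'\in E]+\delta_0 .
\]
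This inequality is preserved by the randomized map and by averaging over the probes.
Theorem~\ref{t:strassen} gives the lifting.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:pads}]
Choose the functions $F_{ij}$ independently and uniformly. Fix $D$, $(i,j)$, $v$ and
$v'$ as in Definition~\ref{d:hide}, and a test $C$ of size at most $2^{\ell/4}$.
Condition on all functions other than $F_{ij}$.

If $f$ is the shared spread labeling, then $k_{ij}=f\langle z^i\rangle$ is uniform
over $\bits^\ell$. For $k\in\bits^\ell$ and $c\in\bits$, let $\pi_k(c)$ be the
probability that $C$ accepts, given $k_{ij}=k$, when the ciphertext at $(i,j)$ is
replaced by $c$ in every output other than $\bot$. These numbers do not depend on
$F_{ij}$, and they are the same for $v$ and $v'$. Therefore
\[
  M[D,v][C]-M[D,v'][C]
  =2^{-\ell}\sum_{k\in\bits^\ell}(-1)^{v_{ij}\oplus F_{ij}(k)}
   \bigl(\pi_k(0)-\pi_k(1)\bigr).
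\]
The signs are independent and uniform. By Hoeffding's inequality, the advantage
exceeds $2^{-\ell/4}$ with probability at most $2\exp(-2^{\ell/2}/2)$.

There are $2^{\poly(\lambda)}$ choices of $D,i,j,v$, and $2^{O(\ell\,2^{\ell/4})}$
choices of $C$. Since $2^{\ell/4}$ is superpolynomial in $\lambda$, the union bound
over all choices tends to $0$. So some choice of the functions keeps all of these
advantages at most $2^{-\ell/4}$. This bound is negligible, and for large $\lambda$
it covers any given polynomial size bound.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:elgamal}]
Let $\mathbb G$ be the group of points. By Hasse's bound,
$|\mathbb G|\le2^{\ell+2}$. For $p\equiv2\pmod3$, \citet{Icart09} gives a
polynomial-time map $\iota:\mathbb F_p\to\mathbb G$ under which every point has at
most four preimages. These can be listed by finding the roots of a quartic, and hence
by a circuit of size $\poly(\ell)$.

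Read $k\in\bits^\ell$ as an element of $\mathbb F_p$. Let $\Match(k,\sk)=1$ if
$\sk\cdot G=\iota(k)$, and let
\[
  \Enc(k,v)=\bigl(yG,\ y\,\iota(k)+vG\bigr)
\]
for uniform $y$ modulo $|\mathbb G|$. To decrypt $(Y,Z)$, return $0$ if
$Z=\sk\cdot Y$ and $1$ otherwise. Every $k$ has a secret key because $G$ generates
$\mathbb G$, and decryption is always correct.

Let $C$ be a test of size $2^{\ell^\gamma}$ with advantage $\eta$ against the scheme.
For $v\in\bits$, define a randomized test on triples $(H,Y,Z)$ as follows. List the
preimages of $H$ that lie in $\bits^\ell$, and choose a uniform index in
$\{1,2,3,4\}$. Reject if the list has no entry with this index. Otherwise call the
entry $k$, and run $C$ on $(k,(Y,Z+vG))$.

For uniform $H$, each $k$ is selected with probability exactly $1/(4|\mathbb G|)$. So
a key is selected with probability at least $1/16$, and it is then uniform. On a
Diffie--Hellman triple, $C$ receives an encryption of $v$. On a uniform triple, its
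input does not depend on $v$. Hence one of the two tests has advantage at least
$\eta/32$ between the two kinds of triple, and we may fix its coins. Its size is
$2^{\ell^\gamma}+\poly(\ell)\le2^{\ell^{\gamma'}}$. We conclude that
$\eta\le32\cdot2^{-\ell^{\gamma'}}\le2^{-\ell^\gamma}$ for large $\ell$.
\end{proof}

\end{document}
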